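\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\def\d{\,{\rm d}}

\title[The question mark function and the eta function]{The moments of the Minkowski question mark function: Toeplitz determinants and the Dedekind eta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find strong asymptotics, with a power saving, for the polynomials orthogonal on the unit circle with respect to the singular measure $\d ?(x)$. The ratio of consecutive Toeplitz determinants is asymptotic to $C\exp(-\frac{\kappa}{4}\log^{2}n-\beta\log n)$, where $\kappa=6\pi^{-2}\log 2$ and $\beta$ is explicit. The reversed monic polynomial of degree $n$, multiplied by $\prod_{k}(1-w^{k})^{\kappa\log n}$, converges in the unit disc to a function without zeros. Thus the Eisenstein series of weight $2$ can be recovered from the moments of $?(x)$.
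\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Minkowski's function is defined on $[0,1]$ by
\[
?([0,a_{1},a_{2},\ldots])=2\sum_{j\geq1}(-1)^{j+1}2^{-(a_{1}+\cdots+a_{j})}.
\]
It is continuous, strictly increasing and singular. Let $\mu$ be the $1$-periodic measure on $\mathbb{R}$ equal to $\d ?$ on $[0,1]$, and put $e(x)=e^{2\pi ix}$. We study the trigonometric moments
\[
d_{k}=\int_{0}^{1}e(kx)\d\mu(x).
\]
They are real, and they are the values $\mathfrak{m}(2\pi ik)$ of the exponential generating function introduced by Alkauskas \cite{A}.

\subsection{Overview of earlier work}
Salem \cite{Sa} asked whether $d_{k}\to0$. Jordan and Sahlsten \cite{JS} proved this, and an explicit rate is given in \cite{A2}. The polynomials orthogonal with respect to $\d ?$ on $[0,1]$ were studied numerically by Dresse and Van Assche \cite{DV} and by Mantica \cite{M}. Mantica conjectured root and ratio asymptotics, and observed that Szeg\H{o} asymptotics cannot hold. He also found the singularity $-\log2/(q^{2}|x-1/q|)$ in the logarithm of the Christoffel function. Mantica and Totik \cite{MT} proved root asymptotics, which determine the norms up to a factor $e^{o(n)}$; Okamura \cite{O} treats other conjugacy measures.

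On the circle, Szeg\H{o}'s theorem says for a singular measure only that the norms of the monic orthogonal polynomials tend to zero. Rosenblatt \cite{R} found power decay for a weight with isolated zeros of the type $e^{-c/|x|}$; see \cite{BG} for a survey. Borichev, Kononova and Sodin \cite{BKS} gave estimates for weights with deep zeros and for some singular measures, including Riesz products. The measure $\mu$ has both difficulties at once: it is singular, and it has a zero of Rosenblatt's type at every rational.

\subsection{Orthogonal polynomials}
The following facts can be found in \cite{Si}. Let $\Phi_{n}(w)$ be the monic polynomials orthogonal with respect to $\mu$ on the circle $w=e(x)$. The reversed polynomial $\Phi_{n}^{*}(w)=w^{n}\Phi_{n}(1/w)$ has no zeros in the closed unit disc. With $\Delta_{n}=\det(d_{j-k})_{j,k=0}^{n}$ and certain $\alpha_{n}\in(-1,1)$,
\begin{equation}\label{rec}
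\Phi_{n+1}=w\Phi_{n}-\alpha_{n}\Phi_{n}^{*},\qquad
E_{n}:=\|\Phi_{n}\|^{2}=\frac{\Delta_{n}}{\Delta_{n-1}}=\prod_{j<n}(1-\alpha_{j}^{2}).
\end{equation}
If $\mathcal{K}_{n}(w)$ is the maximum of $|p(w)|^{2}$ over polynomials of degree at most $n$ with $\|p\|\leq1$, then
\begin{equation}\label{cd}
(1-|w|^{2})\mathcal{K}_{n}(w)E_{n}=|\Phi_{n}^{*}(w)|^{2}-|w\Phi_{n}(w)|^{2}.
\end{equation}

\subsection{Motivation and results}
The Eisenstein series
\[
G_{1}(z)=\frac{\pi^{2}}{3}-8\pi^{2}\sum_{k\geq1}\sigma_{1}(k)e(kz)
\]
occurs twice in \cite{A}. A multiple of it solves the functional equation of the dyadic period function, and its Dirichlet series arises from a divergent product over the $p$-adic distributions of the Calkin--Wilf tree. That paper asks for the connection behind this, and for an explicit description of the moments. We show that $G_{1}$ is contained in the moments themselves. Put $\gamma_{1}=\gamma_{0}-\zeta'(2)/\zeta(2)$, where $\gamma_{0}$ is Euler's constant, and
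\[
\kappa=\frac{6\log2}{\pi^{2}}=0.4213\ldots,\qquad
\beta=\kappa\Big(\gamma_{1}+\log2\pi-\frac{1+\log\log2}{2}\Big)-1=0.1243\ldots.
\]
Our main result, Theorem \ref{main}, states that for some $C,\theta>0$ and some zero-free holomorphic function $S$ on $|w|<1$,
\begin{align}
\frac{\Delta_{n}}{\Delta_{n-1}}&=C\exp\Big(-\frac{\kappa}{4}\log^{2}n-\beta\log n\Big)\big(1+O(n^{-\theta})\big),\label{m1}\\
\Phi_{n}^{*}(w)&=S(w)\prod_{k\geq1}(1-w^{k})^{-\kappa\log n}\,\big(1+O(n^{-\theta})\big).\label{m2}
\end{align}
For $w=e(z)$ the product $\prod(1-w^{k})$ is $e(-z/24)\eta(z)$, and $\eta'/\eta$ is a multiple of $G_{1}$. So Szeg\H{o} asymptotics do hold on the circle, after renormalization by a growing power of the Dedekind eta function.

The paper is arranged as follows. Section 2 describes $\mu$ near rationals. In Section 3 we treat the rationals with small denominators by solving an equilibrium problem and discretizing its solution. This is the method of Rakhmanov, Mhaskar and Saff, see \cite{ST}. On the rest of the circle there is no explicit solution. There, in Section 4, we cut an extremal polynomial into pieces and move the pieces by the modular group, using equidistribution of horocycles. The Eisenstein series appears in Section 5, and the proof is completed in Section 6. The last section compares the result with the $p$-adic product of \cite{A}.

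\section{Some properties of the measure}

A \emph{Farey interval} is an interval $[a/b,c/d]$ with $bc-ad=1$ and $b,d\geq1$. Its level $\ell(I)$ is the number of subdivisions by mediants which lead to $I$ from a unit interval, and $\mu(I)=2^{-\ell(I)}$. For $\Im z>0$, let $D(z)$ be the number of Farey intervals $I$ such that $z$ lies in the open half-disc with diameter $I$. This function is constant on each open triangle of the Farey tessellation.

Let $\gamma\in\Gamma={\sf PSL}_{2}(\mathbb{Z})$ have its pole outside a Farey interval $I$. Then $\gamma I$ is a Farey interval, and $\gamma$ respects the subdivisions of $I$. Hence, for Borel sets $B\subset I$ and for $z$ in the half-disc over $I$,
\begin{equation}\label{cov}
\mu(\gamma B)=2^{\ell(I)-\ell(\gamma I)}\mu(B)=2^{D(z)-D(\gamma z)}\mu(B).
\end{equation}

Throughout, $r=p/q$ is a reduced fraction and $c_{r}=q^{-2}\log2$. Sums over $r$ run through all of $\mathbb{Q}$, subject to the stated conditions. We write $q\sim Q_{1}$ for $Q_{1}\leq q<2Q_{1}$. Such fractions are $(2Q_{1})^{-2}$-separated. Therefore an interval of length $\lambda$ meets
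\begin{equation}\label{sep}
O(1+\lambda Q_{1}^{2})\quad\text{of the intervals }|x-r|\leq q^{-2}\text{ with }q\sim Q_{1}.
\end{equation}
For $|x-r|\leq q^{-2}$ put
\[
u_{r}^{y}(x)=\frac{c_{r}|x-r|}{(x-r)^{2}+y^{2}},\qquad
h_{r}^{y}(x)=\frac{c_{r}}{\max(|x-r|,y)},
\]
and let both functions vanish elsewhere. Note that $u_{r}^{y}\leq h_{r}^{y}$.

\begin{lem}\label{depth}
Let $0<y\leq1/2$, and let $x$ be irrational. Then
\begin{align*}
D(x+iy)\log2&=\sum_{q\leq y^{-1/2}}u_{r}^{y}(x)+O(\log y^{-1}),\\
-\log\mu([x-y,x+y])&\leq\sum_{q\leq y^{-1/2}}h_{r}^{y}(x)+\log2 .
\end{align*}
Moreover, $\mu\{t:|t-r|\leq q^{-2}/j\}\ll2^{-j}$ for $j\geq1$, and every interval of length $y$ has measure at least $e^{-O(1/y)}$.
\end{lem}

\noindent{\it Proof.} Assign each Farey interval of length less than $1$ to its endpoint with the smaller denominator. On either side of $r$, the intervals assigned to $r$ have lengths $q^{-2}/(j+\vartheta)$, $j\geq1$, for some $\vartheta\in(0,1]$. The $j$th one has level at least $j$, which proves the third claim.

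If $x$ is on that side of $r$, then $x+iy$ lies in the $j$th half-disc exactly when
\[
j+\vartheta<\frac{q^{-2}|x-r|}{(x-r)^{2}+y^{2}}.
\]
This has no solutions unless $|x-r|\leq q^{-2}$ and $q\leq y^{-1/2}$. By (\ref{sep}) there are $O(\log y^{-1})$ such $r$, and the first claim follows.

In the same way, at most $h_{r}^{y}(x)/\log2$ of the intervals assigned to $r$ contain $x$ and have length at least $y$, and there are none if $q>y^{-1/2}$. The number of all Farey intervals with these two properties is the level of the first shorter one containing $x$. This proves the second claim. The last one holds because an interval of level $\ell$ has length at most $1/(\ell+1)$. $\blacksquare$

\medskip
The next lemma is the overlap estimate familiar from metric Diophantine approximation.

\begin{lem}\label{overlap}
Let $f,g\geq0$ be even and non-increasing on $[0,\infty)$. Then, with $s=p'/q'$,
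\[
\sum_{\substack{0\leq r<1\\ q\sim Q_{1}}}\ \sum_{\substack{s\neq r\\ q'\sim Q_{2}}}\int_{\mathbb{R}}f(t-r)g(t-s)\d t\ll Q_{1}^{2}Q_{2}^{2}\|f\|_{1}\|g\|_{1}.
\]
\end{lem}

\noindent{\it Proof.} By symmetry let $Q_{1}\leq Q_{2}$. If $0<|r-s|\leq\lambda$, then $pq'-p'q$ takes one of $O(\lambda Q_{1}Q_{2})$ non-zero values. This value and $r$ determine $q'$ modulo $q$. So there are $O(\lambda Q_{1}^{2}Q_{2}^{2})$ such pairs. This proves the claim for indicators of symmetric intervals, and $f,g$ are superpositions of these. $\blacksquare$

\section{The contribution of rationals}

Let $\mathcal{T}_{n}$ be the set of non-negative trigonometric polynomials $T$ of degree at most $n$ with $\int_{0}^{1}T\d\mu\leq1$. A \emph{density} will mean a smooth, positive, $1$-periodic function $\omega$ with $\int_{0}^{1}\omega=1$. Our object is
\[
\mathcal{M}(n,\omega)=\sup_{T\in\mathcal{T}_{n}}\int_{0}^{1}\omega\log T\d x.
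\]
Periodic functions are integrated over one period unless stated otherwise. Implied constants may depend on $\min\omega$ and on finitely many derivatives of $\omega$.

Let $X$ be large and $X/2\leq n\leq2X$. Put $P=X^{a}$, where $a>0$ is a sufficiently small absolute constant, and
\[
\varepsilon=P^{-2},\quad K=P^{5},\quad R=P^{6},\quad L=P^{10},\quad H=P^{14},\quad\Lambda=P^{30}.
\]
We write $u_{r}=u_{r}^{1/n}$, and $h_{r}=h_{r}^{1/n^{6}}$ for $q\leq n^{3}$; for larger $q$ let $h_{r}=0$. Call $r$ \emph{major} if $q\leq Q:=\sqrt{n}/R$. For major $r$ put
\[
\delta=\delta_{r}=\frac{1}{\pi}\sqrt{\frac{c_{r}}{n}},\qquad J_{r}=(r-\delta,r+\delta),
\]
\[
\phi_{r}(z)=\Re\Big(\frac{2c_{r}}{\pi}\,\frac{\arcsin(z/\delta)}{z}+2\pi n\sqrt{\delta^{2}-z^{2}}\Big).
\]
Here $\delta\geq1/n$. We use principal branches in the plane slit along the real rays $|t|\geq\delta$, and $\phi_{r}$ extends continuously to $\mathbb{C}$. Note that $2c_{r}/(\pi\delta)=2\pi n\delta$, and that $\arcsin u+u\sqrt{1-u^{2}}\leq\pi/2$ on $[0,1]$. Thus for real $t$
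\begin{equation}\label{phi}
\phi_{r}(t)=c_{r}/|t|\quad(|t|\geq\delta),\qquad0\leq\phi_{r}(t)\leq\min(c_{r}/|t|,\,2c_{r}/\delta).
\end{equation}
Let $v_{r}(x)=\phi_{r}(x-r)$ for $|x-r|\leq q^{-2}$, and $v_{r}(x)=0$ otherwise. Then $v_{r}\leq h_{r}$, with equality outside $J_{r}$. Define
\begin{gather*}
U_{n}(x)=D(x+i/n)\log2-\log n,\qquad
V_{n}=U_{n}+\sum_{q\leq Q}(v_{r}-u_{r})1_{J_{r}},\\
V_{n}^{*}=\sum_{q\leq Q}v_{r},\qquad Y=\sum_{q>Q}h_{r}.
\end{gather*}
The function $V_{n}$ is our approximation to the logarithm of an extremal $T$. Outside $J_{r}$ we have $0\leq v_{r}-u_{r}\leq c_{r}n^{-2}\delta^{-3}\ll1$. Also $u_{r}\leq R^{2}$ for $q>Q$. So Lemma \ref{depth} and (\ref{sep}) give, almost everywhere,
\begin{equation}\label{VV}
|V_{n}-V_{n}^{*}|\ll\min(Y+\log X,\ R^{2}\log X).
\end{equation}
Since $\int h_{r}\ll q^{-2}\log X$, the functions $U_{n},V_{n},V_{n}^{*},Y$ have $L^{1}$ norms $O(\log^{2}X)$.

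Apply Lemma \ref{overlap} in dyadic ranges of both denominators. This yields
\begin{equation}\label{ov}
\sum_{\substack{0\leq r<1\\ q\leq Q}}\ \sum_{s\neq r}\int_{\mathbb{R}}f_{r}(t-r)h_{s}(t)\d t\ll P^{-1/2}\log^{3}X
\end{equation}
for each of the three choices
\[
f_{r}(t)=1_{|t|\leq2K/(q\sqrt{n})},\qquad P\min(1,\delta_{r}^{2}/t^{2}),\qquad1_{|t|\leq q^{-2}P^{-1/2}}.
\]
Indeed, the resulting bounds are $\log^{2}X$ times $K/R$, $P/R$ and $P^{-1/2}\log X$.

Next, put
\[
N_{n}(K)=\bigcup_{q\leq Q}\Big\{x:|x-r|\leq\frac{K}{q\sqrt{n}}\Big\},\qquad
\chi_{n}(t)=\frac{n}{L}e^{-\pi(nt/L)^{2}}.
\]
The set $N_{n}(2K)$ has measure $O(1/P)$ in a period. As $K/(q\sqrt{n})\geq PL/n$, we have $\chi_{n}*1_{N_{n}(K)}\leq1_{N_{n}(2K)}+e^{-P}$.

Call a periodic function $\nu$ \emph{thin} if $0\leq\nu\ll1$ and its integral outside $N_{n}(K)$ is $O(P^{-13})$. Call a periodic $f\geq0$ \emph{negligible} if
\[
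\int(\chi_{n}*\nu)f\ll P^{-1/3}\quad\text{for all thin }\nu.
\]
Each of the following conditions is sufficient:
\begin{itemize}
\item[(a)] $\int f\ll P^{-1/3}$;
\item[(b)] $\int_{N_{n}(2K)}f\ll P^{-1/3}$, and the averages of $f$ over intervals of length $1/n$ are $O(R^{2}\log^{2}X)$.
\end{itemize}
Constants of size $P^{1/2}\log X$ satisfy (b). So does $Y$, by (\ref{ov}) and (\ref{sep}), and hence so does $|V_{n}-V_{n}^{*}|$.

\begin{lem}\label{major}
Let $T\in\mathcal{T}_{n}$. Then $\log^{+}T\ll n$, and there is a periodic set $\mathcal{E}$ of measure $O(n^{-3})$ such that, almost everywhere,
\[
\log^{+}T\leq W:=2+\sum_{r}h_{r}+O(n)1_{\mathcal{E}}.
\]
Suppose further that
\begin{equation}\label{good}
|x-r|\geq\frac{1}{Hq^{2}}\quad\text{for all major }r.
\end{equation}
Then $|U_{n}(x)|\ll H\log X$, and for real $s$ and $\sigma\geq1$,
\begin{align}
\log\Big|T\Big(x+\frac{s-i\sigma}{n}\Big)\Big|&\leq2\pi\sigma+O\big((1+|s|/\sigma)H\log^{2}X\big),\label{g1}\\
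\log^{+}T(x+s/n)&\ll|s|+H\log^{2}X.\label{g2}
\end{align}
\end{lem}

\noindent{\it Proof.} By Bernstein's inequality, $T\geq\frac12\max T$ on an interval of length $\gg1/n$. Hence $\log^{+}T\ll n$ by Lemma \ref{depth}.

Write $T(t)=e(-nt)p(e(t))$, where $\deg p\leq2n$. Let $\mathcal{E}$ consist of those $t$ for which $e(t)$ is within $n^{-4}$ of a zero of $p$. For $t\notin\mathcal{E}$, the factorization of $p$ shows that $T\geq T(t)/2$ on $[t-n^{-6},t+n^{-6}]$. Lemma \ref{depth} now gives the majorant $W$.

Assume (\ref{good}). The bound for $U_{n}$ follows from Lemma \ref{depth} and (\ref{sep}). We claim that the average of $W$ over $[x-\lambda,x+\lambda]$ is $O(H\log^{2}X)$ for every $\lambda\geq1/n$. This is clear for $Y$ and for the term with $\mathcal{E}$. Consider the sum of $h_{r}$ over major $r$ with $q\sim Q_{1}$. If $\lambda\leq1/(8HQ_{1}^{2})$, it is $O(H)$ on the whole interval. Otherwise its average is $O(H\log X)$ by (\ref{sep}). This proves the claim.

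It follows that the Poisson integral of $W$ at $x+(s+i\sigma)/n$ is $O((1+|s|/\sigma)H\log^{2}X)$. The function $e(-nz)T(z)$ is bounded in the lower half-plane, so the Poisson--Jensen inequality gives (\ref{g1}). Now apply the same inequality to $e(nz)T(z)$ above the line $\Im z=-\sigma/n$. It bounds $\log T(x+s/n)$ by $4\pi\sigma$ plus the Poisson integral of $W$ at $x+(s+2i\sigma)/n$. The choice $\sigma=1+|s|$ gives (\ref{g2}). $\blacksquare$

\begin{prop}\label{upper}
The function $(\log T-V_{n})^{+}$ is negligible, uniformly for $T\in\mathcal{T}_{n}$.
\end{prop}

\noindent{\it Proof.} We may replace $V_{n}$ by $V_{n}^{*}$. Outside the intervals $J_{r}$ we have $\log T-V_{n}^{*}\leq Y+2+O(n)1_{\mathcal{E}}$, which is negligible. On these intervals we verify (a).

Fix a major $r$ and $\lambda\in[\delta,(1+\varepsilon)\delta]$. Slit the plane along the real rays $|t|\geq\lambda$. The function
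\[
\log|T(r+z)|-2\pi n\Re\sqrt{\lambda^{2}-z^{2}}
\]
is subharmonic there. It is bounded above, since $\Re\sqrt{\lambda^{2}-z^{2}}\geq|\Im z|$. Harmonic measure at $x\in(-\lambda,\lambda)$ has the density
\[
p_{\lambda}(x,t)=\frac{\sqrt{\lambda^{2}-x^{2}}}{\pi|t-x|\sqrt{t^{2}-\lambda^{2}}},\qquad|t|>\lambda.
\]
The bounded harmonic function with boundary values $c_{r}/|t|$ is $\frac{2c_{r}}{\pi}\Re(z^{-1}\arcsin(z/\lambda))$. Therefore, for $|x|<\delta$,
\[
\log T(r+x)\leq\frac{2c_{r}}{\pi}\frac{\arcsin(x/\lambda)}{x}+2\pi n\sqrt{\lambda^{2}-x^{2}}+\int_{|t|>\lambda}(W-h_{r})(r+t)p_{\lambda}(x,t)\d t.
\]
The first two terms are at most $\phi_{r}(x)+O(n\delta\sqrt{\varepsilon})$. Further,
\[
\int_{-\lambda}^{\lambda}p_{\lambda}(x,t)\d x=\frac{|t|}{\sqrt{t^{2}-\lambda^{2}}}-1\qquad(|t|>\lambda).
\]
Extend this by zero and average over $\lambda$; the result is $O(P\min(1,\delta^{2}/t^{2}))$. Since $V_{n}^{*}\geq v_{r}$, we obtain
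\[
\int_{J_{r}}(\log T-V_{n}^{*})^{+}\ll\frac{c_{r}}{P}+P\int_{\mathbb{R}}\min\Big(1,\frac{\delta^{2}}{t^{2}}\Big)(W-h_{r})(r+t)\d t.
\]
Sum over major $r\in[0,1)$. The first term gives $O(P^{-1}\log X)$. The terms $h_{s}$ of $W$ are covered by (\ref{ov}). The other two terms of $W$ give $O(P/R+P/n)$. $\blacksquare$

\begin{prop}\label{lower}
There is a trigonometric polynomial $T_{0}\geq n^{-O(1)}$ of degree at most $n$ such that $\int T_{0}\d\mu\leq1/n$ and $(V_{n}-\log T_{0})^{+}$ is negligible.
\end{prop}

\noindent{\it Proof.} Fix a major $r$. We have $\phi_{r}(\delta\zeta)=2\pi n\delta\,\Re F(\zeta)$, where
\[
F(\zeta)=\frac{\arcsin\zeta}{\zeta}+\sqrt{1-\zeta^{2}},\qquad
F'(\zeta)=\frac{\sqrt{1-\zeta^{2}}}{\zeta}-\frac{\arcsin\zeta}{\zeta^{2}}.
\]
The derivative is bounded, so $|\nabla\phi_{r}|\ll n$. For $u>1$,
\[
-\Im F'(u+i0)=\frac{\sqrt{u^{2}-1}}{u}+\frac{\operatorname{arcosh}u}{u^{2}}>0.
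\]
Hence $\phi_{r}$ is subharmonic in $\mathbb{C}$, and its Riesz measure has a bounded even density on the two rays. Let $m(t)$ be the Riesz mass of $\phi_{r}/2$ on $[\delta,t]$. Then
\[
\phi_{r}(z)=\phi_{r}(0)+2\int_{\delta}^{\infty}\log|1-z^{2}/t^{2}|\d m(t),
\]
because the difference is harmonic, even, $O(|z|)$, and zero at the origin.

Define $t_{j}$ by $m(t_{j})=j$, and let $f(z)=\prod_{j\geq1}(1-z^{2}/t_{j}^{2})$. Integration by parts bounds $|\log|f(z)|-\frac12(\phi_{r}(z)-\phi_{r}(0))|$ by the total variation of $\log|1-z^{2}/t^{2}|$ for $t\geq\delta$. The quantity $|1-z^{2}/t^{2}|$ is convex in $t^{-2}$ and is at least $|\Im z|/|z|$. So the variation is at most
\[
\log(1+|z|^{2}/\delta^{2})+2\log(|z|/|\Im z|).
\]
As $|f(z)|\leq f(i|z|)$, the function $f$ has exponential type at most $\pi n$. Also, for real $t$,
\[
(2+n|t|)^{-8}\ll e^{\phi_{r}(0)-\phi_{r}(t)}|f(t+i/n)|^{2}\ll(2+n|t|)^{8}.
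\]
The function
\[
f_{r}(t)=e^{\phi_{r}(0)}f(t+i/n)f(t-i/n)\Big(\frac{\sin(\pi t/10)}{t}\Big)^{10}
\]
is non-negative on $\mathbb{R}$, decays like $t^{-2}$, and has type at most $2\pi(n+\frac12)$. Thus $T_{r}(x)=\sum_{j\in\mathbb{Z}}f_{r}(x+j-r)$ is a trigonometric polynomial of degree at most $n$. By (\ref{phi}) and the third claim of Lemma \ref{depth}, $\int T_{r}\d\mu\leq n^{O(1)}$.

Take $T_{0}=n^{-C_{0}}(1+\sum T_{r})$, summed over major $r\in[0,1)$, with a large constant $C_{0}$. Then $\int T_{0}\d\mu\leq1/n$ and $\log T_{0}\geq\max_{r}v_{r}-O(\log X)$. Only $O(\log X)$ of the $v_{r}$ are non-zero at any point. Distinguishing whether the largest of them exceeds $P^{1/2}$, we get
\[
V_{n}^{*}(x)-\max_{r}v_{r}(x)\ll P^{1/2}\log X+\sum_{q\leq Q}\sum_{s\neq r}1_{|x-r|\leq q^{-2}P^{-1/2}}\,h_{s}(x).
\]
This is negligible by (\ref{ov}). $\blacksquare$

\begin{lem}\label{smooth}
Let $\omega$ be a density. Suppose that $0\leq\omega_{1}\leq\omega$, that $\omega_{1}=0$ on $N_{n}(K)$, and that $\nu=\omega-\omega_{1}$ is thin. Then
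\[
\int\omega_{1}U_{n}=\int(\chi_{n}*\omega_{1})V_{n}+O(P^{-1/3}).
\]
\end{lem}

\noindent{\it Proof.} We have $\omega_{1}U_{n}=\omega_{1}V_{n}$, so we must bound $\int(\omega_{1}-\chi_{n}*\omega_{1})V_{n}$. Observe that $\omega_{1}-\chi_{n}*\omega_{1}=\chi_{n}*\nu-\nu+O(L/n)$. By (\ref{VV}) and condition (b), the part $V_{n}-V_{n}^{*}$ contributes $O(P^{-1/3})$.

The other part equals $\int\omega_{1}(V_{n}^{*}-\chi_{n}*V_{n}^{*})$. Put $\rho_{r}=K/(q\sqrt{n})$. The variation of $v_{r}$ on $|x-r|\geq\rho_{r}/2$ is $O(c_{r}/\rho_{r})$, and $\chi_{n}$ has mass at most $e^{-P}$ outside $[-\rho_{r}/2,\rho_{r}/2]$. So this part is
\[
\ll e^{-P}\log^{2}X+\frac{L}{n}\sum_{\substack{0\leq r<1\\ q\leq Q}}\frac{c_{r}}{\rho_{r}}\ll\frac{L}{KR}=\frac1P.\quad\blacksquare
\]

\section{Transplantation by the modular group}

In this section we show that the difference between $\mathcal{M}(n,\omega)$ and its explicit approximation hardly depends on $n$ or $\omega$.

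Let $g_{n}(x)\in{\sf G}={\sf PSL}_{2}(\mathbb{R})$ be the map $\zeta\mapsto x+\zeta/n$. We use effective equidistribution of horocycles (\cite{KM}, Proposition 2.4.8; see also \cite{St}). There are absolute constants $c_{0},s_{0}>0$ such that, for every density $\omega$ and every $f\in C_{c}^{\infty}(\Gamma\backslash{\sf G})$,
\begin{equation}\label{equi}
\int_{0}^{1}\omega(x)f(\Gamma g_{n}(x))\d x=\int_{\Gamma\backslash{\sf G}}f+O\big(\|f\|_{C^{s_{0}}}n^{-c_{0}}\big).
\end{equation}
Here Haar measure has total mass $1$, and the norm is defined by left-invariant derivatives.

\begin{prop}\label{comp}
Let $\omega,\omega'$ be densities, let $n,m\in[X/2,2X]$, and let $n'\geq(1+3\varepsilon)m$. Then
\[
\mathcal{M}(n',\omega')-\int\omega'(V_{m}+\log\omega')\geq\mathcal{M}(n,\omega)-\int\omega(V_{n}+\log\omega)-O(P^{-1/3}).
\]
\end{prop}

\noindent{\it Proof.} Choose $T\in\mathcal{T}_{n}$ with $T\geq1/(2n)$ and $\int\omega\log T\geq\mathcal{M}(n,\omega)-O(1/n)$. By Lemma \ref{major}, $|\log T|\ll n$ and $\int|\log T|\ll\log^{2}X$. Let $T_{0}$ be given by Proposition \ref{lower} in degree $m$; it obeys the same two bounds. We shall build a competitor of degree $n'$ from $T_{0}$ and pieces of $T$.

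\medskip
\emph{Step 1: matching two horocycles.} Put $\varrho=\Lambda^{-4}$. The elements $g$ for which $z=g(i)$ satisfies $0<\Re z<1$, $|z|>1$, $|z-1|>1$ form a fundamental domain for $\Gamma$. These points $z$ lie in one Farey triangle. Up to Haar measure $O(\varrho)$, fill the domain with disjoint cubes $B$ of side $\varrho$ in Iwasawa coordinates, lying below $\Im z=1/\varrho$.

Each $1_{B}$ has a smooth minorant with integral at least $(1-\varrho)|B|$ and norm $P^{O(1)}$. If $a$ is small enough, (\ref{equi}) shows that the images of $\omega\d x$ under $g_{n}$ and of $\omega'\d x'$ under $g_{m}$ both give $B$ mass at least $(1-2\varrho)|B|$. Couple portions of exactly this mass within each cube.

We obtain a measure on $[0,1)^{2}$ of mass $1-O(\varrho)$, with marginal densities at most $\omega$ and $\omega'$. For almost every pair $(x,x')$ there is $\gamma\in\Gamma$, depending measurably on the pair, such that
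\begin{equation}\label{psi}
\psi:=g_{n}(x)^{-1}\gamma g_{m}(x')=\mathrm{Id}+O(\varrho),\qquad D(\gamma(x'+i/m))=D(x+i/n).
\end{equation}
Let $\Pi$ be the restriction of this measure to the pairs with the following properties.
\begin{itemize}
\item[(i)] $x\notin N_{n}(K)$ and $x'\notin N_{m}(K)$.
\item[(ii)] Condition (\ref{good}) holds for $x$ in degree $n$ and for $x'$ in degree $m$.
\item[(iii)] The window $\mathcal{W}=[x'-\Lambda/m,x'+\Lambda/m]$ lies in a Farey interval $I$ of length at most $2\Lambda^{3}/m$.
\end{itemize}

Condition (ii) removes mass $O(H^{-1}\log X)$. For (iii), take the Farey dissection of order $Q_{0}=\sqrt{m}/\Lambda$. The points within $\Lambda/m$ of its nodes have measure $O(1/\Lambda)$. An interval of the dissection with smaller denominator $b$ has length at most $2/(bQ_{0})$. Those with $b<Q_{0}/\Lambda$ have total length $O(1/\Lambda)$, and the others are short enough. So (iii) removes mass $O(1/\Lambda)$.

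For (i), observe that $x\in N_{n}(K)$ exactly when the lattice
\[
g_{n}(x)^{-1}\mathbb{Z}^{2}=\{(\sqrt{n}(p-qx),\,q/\sqrt{n}):p,q\in\mathbb{Z}\}
\]
has a non-zero vector in $[-K,K]\times[-1/R,1/R]$. The matrix $\psi$ maps the lattice of $x'$ to that of $x$. So if $x'\in N_{m}(K)$, the lattice of $x$ has a non-zero vector within $O(\varrho K)$ of this box. Summing over $p$ and $q$, we see that such $x$ outside $N_{n}(K)$ have measure $O(\varrho K^{2}+K/\sqrt{n})$. The same holds with $x$ and $x'$ interchanged.

Thus the marginal densities $\omega_{1},\omega_{1}'$ of $\Pi$ satisfy the hypotheses of Lemma \ref{smooth}, in degrees $n$ and $m$ respectively.

For each remaining pair define a function on $\mathbb{R}$ by
\[
G(t)=\frac{e^{U_{m}(x')-U_{n}(x)}}{\omega(x)}\,\chi_{n}(\gamma t-x)\,T(\gamma t)\,\gamma'(t).
\]
It is continuous, with value $0$ at the pole of $\gamma$. By Lemma \ref{major}, the constant in front is $\exp(O(H\log X))$. Put
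\[
F(t)=\int\sum_{j\in\mathbb{Z}}G(t+j)\d\Pi(x,x').
\]
We use the coordinates $t=x'+\zeta'/m$ and $\gamma t=x+\zeta/n$, in which $\zeta=\psi\zeta'$. On $\mathcal{W}$ we have
\begin{equation}\label{near}
\zeta=\zeta'+O(\Lambda^{-2}),\qquad\frac{n}{m}\gamma'(t)=\psi'(\zeta')=1+O(\Lambda^{-3}).
\end{equation}

\medskip
\emph{Step 2: the mass of $F$.} By (\ref{psi}), the pole of $\gamma$ is at distance $\gg\Lambda^{4}/m$ from $x'$, so it lies outside $I$. The point $x'+i/m$ is in the half-disc over $I$. Hence (\ref{cov}), (\ref{psi}) and (\ref{near}) give
\[
\int_{\mathcal{W}}G\d\mu\leq\frac{1+O(1/\Lambda)}{\omega(x)}\int_{\mathbb{R}}\chi_{n}(t-x)T(t)\d\mu(t).
\]
Outside $\mathcal{W}$ we have $|\zeta|\geq\Lambda/2=L^{3}/2$ and $\psi'(\zeta')\ll(1+\zeta^{2})/(1+\zeta'^{2})$. By (\ref{g2}), $G(t)\ll e^{-L}/(1+\zeta'^{2})$ there. So $F$ is continuous. Since $\omega_{1}\leq\omega$, integration against $\Pi$ yields
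\begin{equation}\label{mass}
\int_{0}^{1}F\d\mu\leq1+O(1/\Lambda).
\end{equation}

\medskip
\emph{Step 3: the spectrum of $F$.} Let $k>n'$ and $\xi=k/m$, so that $\xi\geq1+3\varepsilon$. After a change of variable,
\[
\Big|\int_{\mathbb{R}}G(t)e(-kt)\d t\Big|\leq e^{O(H\log X)}\Big|\int_{\mathbb{R}}e^{-\pi\zeta^{2}/L^{2}}T(x+\zeta/n)\,e(-\xi\psi^{-1}\zeta)\d\zeta\Big|.
\]
The last factor of the integrand is bounded and holomorphic in the lower half-plane. We move the contour to $\zeta=s-i\sigma$, where $\sigma=\varepsilon L^{2}$. Let $(c,d)=(0,1)+O(\varrho)$ be the bottom row of $\psi^{-1}$. The error term of (\ref{g1}) is at most $s^{2}/L^{2}+O(H\log^{2}X)$, because $(HL/\sigma)^{2}=P^{12}$. So the logarithm of the modulus of the integrand is at most
\[
-\frac{2s^{2}}{L^{2}}+\pi\varepsilon^{2}L^{2}+2\pi\sigma\Big(1-\frac{\xi}{|c\zeta+d|^{2}}\Big)+O(H\log^{2}X).
\]
For $|s|\leq\Lambda$ the bracket is at most $-\varepsilon\xi$. The second and third terms then total at most $-\pi\varepsilon^{2}L^{2}\xi=-\pi P^{16}\xi$, which outweighs $H\log^{2}X$. For $|s|>\Lambda$ the first term outweighs all the positive terms, and $\exp(-2\pi\sigma\xi/|c\zeta+d|^{2})\ll s^{4}/\xi^{2}$.

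Hence $|\widehat{F}(k)|\ll\xi^{-2}\exp(-P^{16})$. Negative $k$ follow by conjugation. The Fourier partial sum $F_{n'}$ of degree $n'$ therefore satisfies $|F-F_{n'}|\leq e^{-P}\leq T_{0}$. So $F_{n'}+2T_{0}\geq F+T_{0}$, and by (\ref{mass}) this trigonometric polynomial has mass at most $1+O(1/P)$. Thus
\begin{equation}\label{compet}
\mathcal{M}(n',\omega')\geq\int\omega'\log(F+T_{0})-O(1/P).
\end{equation}

\medskip
\emph{Step 4: the logarithm.} Put
\[
g(t)=(1-P^{-1})\chi_{n}(\gamma t-x)\gamma'(t)1_{\mathcal{W}}(t),\qquad
\widetilde{\omega}(t)=\int\sum_{j\in\mathbb{Z}}g(t+j)\d\Pi.
\]
By (\ref{near}), $\chi_{n}(\gamma t-x)\gamma'(t)=(1+O(1/\Lambda))\chi_{m}(t-x')$ on $\mathcal{W}$. Also $\chi_{m}*\omega'=\omega'+O(L/m)$. Consequently
\[
\widetilde{\omega}\leq\omega',\qquad\widetilde{\omega}=\chi_{m}*\omega_{1}'+O(1/P).
\]
For fixed $t$, the weights $g(t+j)\d\Pi/\omega'(t)$ and $1-\widetilde{\omega}(t)/\omega'(t)$ have total mass $1$. Apply Jensen's inequality with these weights to the values $\omega'(t)G(t+j)/g(t+j)$ and $T_{0}(t)$. Their mean is at most $F(t)+T_{0}(t)$. Multiplying by $\omega'(t)$ and integrating, we find
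\[
\int\omega'\log(F+T_{0})\geq\int\!\!\int_{\mathcal{W}}g\log\frac{\omega'G}{g}\d t\d\Pi+\int(\omega'-\widetilde{\omega})\log T_{0}.
\]
On $\mathcal{W}$,
\[
\log\frac{\omega'G}{g}=\log T(\gamma t)-U_{n}(x)+U_{m}(x')+\log\frac{\omega'(x')}{\omega(x)}+O(1/P).
\]
Substitute $\gamma t$ for $t$ in the inner integral. Up to $O(P^{-1}\log^{2}X)$, the lower bound becomes
\begin{multline*}
\Big[\int(\chi_{n}*\omega_{1})\log T-\int\omega_{1}U_{n}\Big]
+\Big[\int\omega_{1}'U_{m}+\int\big(\chi_{m}*(\omega'-\omega_{1}')\big)\log T_{0}\Big]\\
+\int\omega'\log\omega'-\int\omega\log\omega.
\end{multline*}
By Lemma \ref{smooth}, the first bracket is $\int(\chi_{n}*\omega_{1})(\log T-V_{n})+O(P^{-1/3})$. By Proposition \ref{upper}, this is at least $\int\omega(\log T-V_{n})-O(P^{-1/3})$. By Lemma \ref{smooth} and Proposition \ref{lower}, the second bracket is at least $\int\omega'V_{m}-O(P^{-1/3})$. Together with (\ref{compet}), this proves the Proposition. $\blacksquare$

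\section{The Eisenstein series}

It remains to evaluate $\int\omega V_{n}$. For $\omega=1$, the first part of the calculation is close to the analysis of the subtractive Euclidean algorithm by Yao and Knuth \cite{YK}. Put
\[
\langle\omega\rangle=\sum_{k\neq0}\sigma_{-1}(|k|)\,\widehat{\omega}(k).
\]

\begin{prop}\label{arith}
For every density $\omega$,
\[
\int\omega V_{n}=\frac{\kappa}{4}\log^{2}n+\big(\beta+\kappa\langle\omega\rangle\big)\log n+C_{1}(\omega)+C_{2}(R)+O(1/P),
\]
where $C_{1}$ depends only on $\omega$ and $C_{2}$ only on $R$.
\end{prop}

\noindent{\it Proof.} In this proof ``const'' denotes quantities depending only on $\omega$. Put $y=1/n$, $\omega_{0}=\omega-1$ and
\[
\Omega_{q}=\sum_{\substack{p\bmod q\\(p,q)=1}}\omega_{0}(p/q)=\sum_{k\neq0}\widehat{\omega}(k)\mathfrak{c}_{q}(k),
\]
where $\mathfrak{c}_{q}(k)$ is the Ramanujan sum. As $|\mathfrak{c}_{q}(k)|\leq|k|$, we have $\Omega_{q}\ll1$. Ramanujan's expansion of $\sigma_{-1}$ gives
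\begin{equation}\label{ram}
\sum_{q\geq1}\frac{\Omega_{q}}{q^{2}}=\frac{6}{\pi^{2}}\langle\omega\rangle.
\end{equation}

We first integrate $D$. Let $f(u)=\sqrt{\max(1-u^{2},0)}$. At height $y$, the half-disc over $I$ lies above an interval $I_{y}\subset I$ of length $|I|f(2y/|I|)$. Let $r_{I}$ be the endpoint of $I$ with the smaller denominator (either endpoint for $[0,1]$). We have $|I|-|I_{y}|\leq\min(|I|,2y)$, and $\sum|I|^{3/2}<\infty$ over $I\subset[0,1]$. Hence
\[
\int_{0}^{1}\omega(x)D(x+iy)\d x=\sum_{I}\int_{I_{y}}\omega=\sum_{I}|I_{y}|+\sum_{I}|I_{y}|\,\omega_{0}(r_{I})+\text{const}+O(y^{1/2}).
\]

The intervals $I\subset[0,1]$ correspond to ordered coprime pairs $(b,d)$, and $|I|=1/(bd)$. By Dirichlet's divisor formula and M\"obius inversion, the number of pairs with $bd\leq t$ is $\frac{6}{\pi^{2}}t(\log t+2\gamma_{1}-1)+O(t^{2/3})$. Partial summation, together with $\int_{0}^{1}(f(u)-1)\frac{{\rm d}u}{u}=\log2-1$, gives
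\[
\sum_{I}|I_{y}|=\frac{6}{\pi^{2}}\Big(\frac12\log^{2}n+(2\gamma_{1}-1)\log n\Big)+\text{const}+O(y^{1/3}).
\]

Apart from the term $I=[0,1]$, the second sum is
\[
\sum_{q\geq1}\sum_{j>q}\frac{f(2yqj)}{qj}\,b_{q}(j),\qquad b_{q}(j)=\omega_{0}(\bar{j}/q)+\omega_{0}(-\bar{j}/q).
\]
Here $j\bar{j}\equiv1\pmod q$, and $b_{q}(j)=0$ if $(j,q)>1$. The mean value of $b_{q}$ is $2\Omega_{q}/q$. By completion and Weil's bound $|S(k,l;q)|\leq\sigma_{0}(q)(k,q)^{1/2}q^{1/2}$ for Kloosterman sums \cite{IK}, the partial sums of $b_{q}-2\Omega_{q}/q$ are $O(q^{2/3})$.

On $j>q$, the weight $(1-f(2yqj))/(qj)$ has supremum and variation $O(\min(y,q^{-2}))$. So the oscillating part of $b_{q}$ contributes $\text{const}+O(y^{1/6})$. For the mean part use
\[
\sum_{j\geq1}\frac{f(ju)}{j}=\log\frac1u+\gamma_{0}+\log2-1+O(u)
\]
when $q\leq y^{-1/4}$, and estimate trivially otherwise. By (\ref{ram}), it contributes $\frac{12}{\pi^{2}}\langle\omega\rangle\log n+\text{const}+O(y^{1/6})$. Altogether,
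\begin{equation}\label{Uint}
\int\omega U_{n}=\kappa\Big(\frac12\log^{2}n+\big(2\gamma_{1}-1+2\langle\omega\rangle\big)\log n\Big)-\log n+\text{const}+O(n^{-1/6}).
\end{equation}

We turn to $V_{n}-U_{n}$. Since $\int_{-1}^{1}u^{-1}\arcsin u\d u=\pi\log2$,
\[
\int_{J_{r}}v_{r}=c_{r}(1+2\log2),\qquad\int_{J_{r}}u_{r}=c_{r}\log\Big(1+\frac{c_{r}n}{\pi^{2}}\Big).
\]
On $J_{r}$ we have $\omega=\omega(r)+O(\delta_{r})$. With $c_{*}=\log2/(4e\pi^{2})$ this gives
\begin{equation}\label{gap}
\int\omega(V_{n}-U_{n})=-\log2\sum_{q\leq Q}\frac{\varphi(q)+\Omega_{q}}{q^{2}}\log\frac{c_{*}n}{q^{2}}+O(1/P).
\end{equation}
Up to $O(Q^{-1}\log^{2}Q)$, we have
\[
\sum_{q\leq Q}\frac{\varphi(q)}{q^{2}}=\frac{6}{\pi^{2}}(\log Q+\gamma_{1}),\qquad
\sum_{q\leq Q}\frac{\varphi(q)\log q}{q^{2}}=\frac{3}{\pi^{2}}\log^{2}Q+\text{const}.
\]
Insert $\log Q=\frac12\log n-\log R$. The terms with $\log n\log R$ cancel, and (\ref{gap}) becomes
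\[
-\kappa\Big(\frac14\log^{2}n+\big(\gamma_{1}+\tfrac12\log c_{*}+\langle\omega\rangle\big)\log n\Big)+\text{const}+C_{2}(R)+O(1/P).
\]
Add (\ref{Uint}), and note that $\beta=\kappa(\gamma_{1}-1-\frac12\log c_{*})-1$. $\blacksquare$

\section{Strong asymptotics}

\begin{thm}\label{main}
There are constants $C,\theta>0$ and a zero-free holomorphic function $S(w)=\exp\sum_{k\geq1}s_{k}w^{k}$ on the unit disc such that $(\ref{m1})$ holds, and $(\ref{m2})$ holds uniformly on compact subsets of the disc. The coefficients are given by
\begin{multline*}
\frac{s_{k}}{\log2}=\lim_{n\to\infty}\Big(\int_{0}^{1}D(x+i/n)\cos2\pi kx\d x-\frac{12}{\pi^{2}}\sigma_{-1}(k)\log n\Big)\\
+\sum_{q\geq1}\frac{\mathfrak{c}_{q}(k)}{q^{2}}\log\frac{4e\pi^{2}q^{2}}{\log2}.
\end{multline*}
\end{thm}

\begin{cor}
For $\Im z>0$ and $w=e(z)$,
\[
G_{1}(z)=\frac{\pi^{2}}{3}-\frac{4\pi^{4}}{3\log2}\lim_{n\to\infty}\frac{w(\Phi_{n}^{*})'(w)}{\Phi_{n}^{*}(w)\log n}.
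\]
For each $k\geq1$, the sum of the $k$th powers of the zeros of $\Phi_{n}$ is
\[
-\kappa\,\sigma_{1}(k)\log n-ks_{k}+O_{k}(n^{-\theta}).
\]
\end{cor}

\begin{cor}
For some constants $C',C''$,
\begin{align*}
\log\Delta_{n}&=-\frac{\kappa}{4}n\log^{2}n+\Big(\frac{\kappa}{2}-\beta\Big)n\log n+C'n+O(n^{1-\theta}),\\
\sum_{j<n}\alpha_{j}^{2}&=\frac{\kappa}{4}\log^{2}n+\beta\log n+C''+o(1).
\end{align*}
\end{cor}

The first Corollary is the logarithmic derivative of (\ref{m2}). The second follows from (\ref{m1}) and (\ref{rec}). These give $\alpha_{n}^{2}\ll n^{-\theta}$ and $\sum_{n\leq j<2n}\alpha_{j}^{2}\ll\log n$, so $\sum\alpha_{j}^{4}$ converges.

\medskip
\noindent{\it Proof of Theorem \ref{main}.} Put $\theta=a/3$ and
\[
\mathcal{R}(n,\omega)=\mathcal{M}(n,\omega)-\int\omega\log\omega-\frac{\kappa}{4}\log^{2}n-\big(\beta+\kappa\langle\omega\rangle\big)\log n-C_{1}(\omega).
\]
This does not involve $X$. For $n,n'\in[X,2X]$, apply Propositions \ref{comp} and \ref{arith} with $m=\lfloor n'/(1+3\varepsilon)\rfloor$. The terms $C_{2}(R)$ cancel, and replacing $m$ by $n'$ in the main term costs $O(\varepsilon\log X)$. So $\mathcal{R}(n',\omega')\geq\mathcal{R}(n,\omega)-O(X^{-\theta})$, and the reverse inequality holds by symmetry. Summing over dyadic $X$, we obtain
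\begin{equation}\label{lim}
\mathcal{R}(n,\omega)=\mathcal{R}_{0}+O(n^{-\theta}),
\end{equation}
where $\mathcal{R}_{0}$ does not depend on $\omega$.

Now take the Poisson kernel $\omega_{w}(x)=(1-|w|^{2})/|e(x)-w|^{2}$. All our estimates are uniform for $w$ in a compact subset of the disc. For a polynomial $p$ we have $\log|p(w)|^{2}\leq\int\omega_{w}\log|p(e(x))|^{2}\d x$, with equality if $p$ has no zeros in the open disc. By the Fej\'er--Riesz theorem, it follows that $\mathcal{M}(n,\omega_{w})=\log\mathcal{K}_{n}(w)$. Also
\[
\int\omega_{w}\log\omega_{w}=-\log(1-|w|^{2}),\qquad
\langle\omega_{w}\rangle=-2\sum_{k\geq1}\log|1-w^{k}|.
\]
Since $\mathcal{K}_{n}(0)=1/E_{n}$, the case $w=0$ of (\ref{lim}) is (\ref{m1}). In particular, $\alpha_{n}\ll n^{-\theta/2}$.

By (\ref{rec}), the Blaschke products $b_{n}=\Phi_{n}/\Phi_{n}^{*}$ satisfy
\[
|b_{n+1}|=\Big|\frac{wb_{n}-\alpha_{n}}{1-\alpha_{n}wb_{n}}\Big|\leq|w||b_{n}|+|\alpha_{n}|.
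\]
So $b_{n}\ll n^{-\theta/2}$ on compact sets. Now (\ref{cd}) and (\ref{lim}) give
\[
2\Re\Big(\log\Phi_{n}^{*}(w)+\kappa\log n\sum_{k\geq1}\log(1-w^{k})\Big)=C_{1}(\omega_{w})-C_{1}(1)+O(n^{-\theta}).
\]
The function in brackets is holomorphic and vanishes at $0$. By the Borel--Carath\'eodory inequality it converges, at the same rate, to a holomorphic function $\log S$. This is (\ref{m2}).

Finally, by Proposition \ref{arith}, $2\log|S(w)|$ is the locally uniform limit of $\int(\omega_{w}-1)V_{n}-\kappa\langle\omega_{w}\rangle\log n$. As $V_{n}$ is even, $s_{k}=\lim(\widehat{V}_{n}(k)-\kappa\sigma_{-1}(k)\log n)$. The stated formula follows from (\ref{gap}), applied to $\omega=1+\frac12\cos2\pi kx$ and to $\omega=1$. $\blacksquare$

\section{Conclusion}

The Eisenstein series entered through (\ref{ram}). Each rational $r$ contributes $c_{r}\log n$ to the logarithm of the extremal polynomial, and the formal sum $\sum_{r}q^{-2}\delta(x-r)$ has Fourier coefficients $\frac{6}{\pi^{2}}\sigma_{-1}(|k|)$ for $k\neq0$.

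These weights also have a $p$-adic description. Let $\mu_{p}'$ be the $p$-adic limit distribution of the Calkin--Wilf tree, normalized so that $\mu_{p}'(\mathbb{Z}_{p}^{*})=1$. By \cite{A}, Theorem 4, we have $\mu_{p}'(p^{j}\mathbb{Z}_{p}^{*})=p^{-|j|}$. Hence, for $r\neq0$,
\[
c_{r}=\log2\cdot|r|\prod_{p}\mu_{p}'(r\mathbb{Z}_{p}^{*}).
\]
The formal termwise Mellin transform of the above Fourier series is
\[
\frac{12}{\pi^{2}}(2\pi)^{-s}\cos\Big(\frac{\pi s}{2}\Big)\Gamma(s)\zeta(s)\zeta(s+1).
\]
This is exactly the function $\zeta_{\mathcal{T}}(s)$ obtained in \cite{A} from a divergent Euler product. Theorem \ref{main} produces its coefficients, by a convergent process, from the real distribution alone.

Some questions remain. We have no formula for the constant $C$, and the exponent $\theta$ given by the proof is very small. We have not treated the Hankel determinants of the power moments $\int_{0}^{1}x^{j}\d ?(x)$, for which the endpoints $0$ and $1$ need a separate analysis.

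\end{document}
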